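# Index-Compressing Lower Bounds and the Complexity of the Theory of Finite Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deciding whether a first-order sentence holds in every finite field is a classical problem of logic and number theory. Ax proved it decidable in 1968, and Fried and Sacerdote gave a primitive recursive algorithm in 1976. To our knowledge, it has remained open whether there is an elementary algorithm, that is, one whose runtime is a tower of exponentials of fixed height.

We show that there is none: the theory of finite fields is TOWER-complete. The same holds for pseudofinite fields, and for both theories in every fixed positive characteristic. More precisely, the height of the tower is linear in the number of quantifier blocks. Our lower bound, like a self-reduction for quantified Boolean formulas, pays for an exponentially smaller parameter with additional quantifiers. We complement it with an algorithm that spends a constant number of exponentials per block.

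## 1 Introduction

The *theory of finite fields* consists of the first-order sentences about addition and multiplication that are true in every finite field. It contains, for instance, each instance of Chevalley's theorem on zeros of forms. Its infinite models are the *pseudofinite fields*, whose study has led to uniform point-counting results [4, 11] and to the model theory of difference fields [5].

Ax [1] proved that the theory is decidable. Fried and Sacerdote [12] introduced Galois stratification and obtained a primitive recursive decision procedure. Kiefe [15] showed that, over pseudofinite fields, every formula is equivalent to a Boolean combination of formulas with a single quantifier. In this respect the theory resembles that of algebraically closed fields, which has an elementary decision procedure [13].

However, no elementary procedure has been found for finite fields, and the lower bounds known to us are all elementary. Determining the complexity of the theory is one of the open problems collected by Compton and Henson [6, Section 10]. This gap raises the following question: *must the cost of deciding a sentence over finite fields grow by an exponential every time a few quantifier blocks are added?*

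### 1.1 Overview of Contributions

We answer this question affirmatively and determine the complexity of the theory. All of our results are unconditional.

1. The theories of finite fields and of pseudofinite fields are TOWER-complete, as are their restrictions to any fixed characteristic $p>0$.
2. On sentences with $\ell\ge 6$ quantifier blocks, each of these theories is in $\mathcal O(\ell)$-EXPTIME and is $(\lfloor \ell/2\rfloor-2)$-EXPTIME-hard.
3. The smallest finite field satisfying a sentence can be non-elementarily large in the length of the sentence.

**1. Lower Bounds.** The hardness results of Section 4 do not depend on a particular axiomatization. They hold for the theory of every infinite class of finite fields of one characteristic, and for the complete theory of every single pseudofinite field of positive characteristic. They do not cover the class of prime fields.

**2. Upper Bounds.** Section 5 eliminates an entire quantifier block in elementary time, simultaneously in all characteristics. Hence the tower height in our lower bound is optimal up to a constant factor.

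**3. Implications for Models and Normal Forms.** Together, the two bounds show that Kiefe's normal form cannot be computed in elementary time. They also determine, up to a constant factor in the tower height, how large the smallest model of a sentence can be.

| Input | Known | Upper bound | Lower bound |
|---|---|---|---|
| any sentence | primitive recursive [12] | TOWER (Thm. 5.8) | TOWER-hard (Thm. 4.6) |
| $\ell$ blocks | primitive recursive [12] | $\mathcal O(\ell)$-EXPTIME (Thm. 5.8) | $(\lfloor\ell/2\rfloor-2)$-EXPTIME-hard (Thm. 4.6) |

*Table 1: Complexity of the theory of finite fields.*

### 1.2 Approach and Techniques

We present our lower bound in the style of the self-reduction of Fichte, Ganian, Hecher, Slivovsky, and Ordyniak [8] for quantified Boolean formulas (QBFs), which builds on [9, 19]. They replace direct access to a set of $k$ variables by $\mathcal O(\log k)$ index and value variables, whose consistency is checked by a new universal block. The parameter drops exponentially, and iterating the step gives a tower.

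We make a similar trade for sentences about fields. The parameter is the size of an auxiliary set of field elements on which a computation is laid out. One step replaces a set of size $2^N$ by a set of $N$ indices, at the cost of two quantifier blocks. Unlike a set of Boolean variables, the auxiliary set is never written down, so its initial size may be a tower.

The obstacle is that an index must be a single field element, and the set of indices must be finite and definable. We overcome it with trace duality. In characteristic $p$, an element $x$ assigns the value $\mathrm{Tr}(xs)$ to an index $s$. Quantifying universally over $x$ defines the $\mathbb F_p$-span of the indices, which is an exponentially larger *finite* set. Taking reciprocals turns that set into independent indices again.

Several ingredients are classical. Coding finite sets by solvability of equations goes back to Duret [7]. Intersections of scaled Artin–Schreier subgroups, which appear in our reduction, are central to the work of Kaplan, Scanlon, and Wagner [14]. Short definitions of large sets are the basis of the lower bounds in [6, 10], and our machine encoding follows Büchi [2]. The upper bound is a quantitative form of Galois stratification [12], phrased in terms of the Frobenius automorphism. The new contributions are the iterable exponential step and the block-by-block bound that matches it.

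## 2 Preliminaries

**Formulas.** We use the language of rings $\{0,1,+,-,\cdot\}$ and the connectives $\neg,\wedge,\vee,\to$. Every atom can be read as $f=0$ for an integer polynomial $f$. The length of $\varphi$ is $\|\varphi\|$. We write $\varphi(a,K)$ for the set that $\varphi(x,v)$ defines in a structure $K$ when $x=a$.

A prenex formula has *quantifier depth* $\ell$ if its prefix consists of at most $\ell$ blocks of like quantifiers. The classes $\Sigma_\ell$ and $\Pi_\ell$ are defined as usual. We also use these terms for formulas that the standard prenexing rules bring into this form in polynomial time.

**Computational Complexity.** Let $\mathsf{tow}(0,n)=n$ and $\mathsf{tow}(k+1,n)=2^{\mathsf{tow}(k,n)}$. The class $k$-EXPTIME is deterministic time $\mathsf{tow}(k,n^{\mathcal O(1)})$, and hardness for it refers to polynomial-time reductions. A bound is *elementary* if it is at most $\mathsf{tow}(c,n)$ for a constant $c$.

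The class TOWER [20] consists of the problems decidable in time $\mathsf{tow}(E(n),1)$ for some elementary $E$. Hardness for it refers to elementary-time reductions. By the time hierarchy theorem, a TOWER-hard problem has no elementary algorithm.

**Finite Fields.** Let $\mathrm{FF}$ be the set of sentences true in all finite fields, and $\mathrm{FF}^\infty$ the set of those true in all sufficiently large finite fields. Define $\mathrm{FF}_p$ and $\mathrm{FF}_p^\infty$ likewise for fields of characteristic $p$. By compactness, $\mathrm{FF}^\infty$ is the theory of pseudofinite fields, and $\mathrm{FF}_p^\infty$ is the theory of those of characteristic $p$.

**Proposition 2.1** (Trace [18, Chapter 2]). *Let $F$ be a finite field of characteristic $p$ with trace $\mathrm{Tr}:F\to\mathbb F_p$. Then $\mathrm{Tr}(u)=0$ if and only if $u=z^p-z$ for some $z\in F$. Every $\mathbb F_p$-linear map $F\to\mathbb F_p$ has the form $y\mapsto \mathrm{Tr}(xy)$ for some $x\in F$.*

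**Algebraic Sets.** The remaining facts are needed only for the upper bound. Let $K$ be algebraically closed. *Closed* means Zariski closed, and *component* means irreducible component. The degree of a closed set is the sum of the degrees of its components. We write $V(f)$ for the zero set of $f$.

**Proposition 2.2** (Degree Bounds [13]). *Closed sets $V,W\subseteq K^m$ satisfy $\deg(V\cap W)\le \deg V\cdot\deg W$. A polynomial of degree at most $d$, where $d\geq1$, has a zero set of degree at most $d$. Every closed set $V$ is the common zero set of polynomials of degree at most $\deg V$.*

For a prime power $q$, let $\Omega$ be the algebraic closure of $\mathbb F_q$, and let $\sigma(a)=a^q$. We apply $\sigma$ to tuples and matrices entry by entry.

**Proposition 2.3** (Explicit Lang–Weil Bound [3]). *Let $V\subseteq\Omega^m$ be closed, of dimension $r$ and degree at most $\delta$, with $\sigma V=V$. Then $|V\cap\mathbb F_q^m|\le\delta q^r$. If $V$ is irreducible, $r\ge1$, and $q>2(r+1)\delta^2$, then*
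$$|V\cap\mathbb F_q^m|\ \ge\ q^r-\delta^2q^{r-1/2}-5\delta^{13/3}q^{r-1}.$$

**Proposition 2.4** (Effective Nullstellensatz [16]). *Let $m\ge2$ and $d\ge3$. If polynomials $f_i\in K[z_1,\dots,z_m]$ of degree at most $d$ have no common zero, then $\sum_i g_if_i=1$ for some $g_i$ of degree at most $d^m$.*

**Proposition 2.5** (Effective Chebotarev Theorem [17]). *There is a constant $C$ with the following property. For every Galois number field $L$ and every conjugacy class of $\mathrm{Gal}(L/\mathbb Q)$, some prime $p\le 2|\mathrm{disc}\,L|^{C}$ is unramified in $L$ and has that class as its Frobenius class.*

Proposition 2.4 has the following standard consequence. Statements marked with $\star$ are proved in the appendix.

**Lemma 2.6** ($\star$). *For every fixed $c$, a formula of quantifier depth $c$ can be converted in elementary time into a quantifier-free formula that is equivalent to it in all algebraically closed fields.*

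## 3 Index-Compressing Reductions

Fix a prime $p$ throughout this section and the next. We first define the parameter that our reduction decreases.

**Definition 3.1** (Compressing Reduction). An *$A$-sentence* is a sentence in the language of rings with an additional unary predicate $A$. It is *$N$-true* if, for every $N'\ge N$, it holds in all sufficiently large finite fields of characteristic $p$ under every interpretation of $A$ by a set of exactly $N'$ elements.

A map $\mathcal R$ on $A$-sentences is a *compressing reduction* if it satisfies two conditions:

1. If $\psi$ has no model, then $\mathcal R(\psi)$ has no model.
2. If $\psi$ is $2^N$-true, then $\mathcal R(\psi)$ is $N$-true.

Once the parameter is small, the predicate $A$ can be replaced by an explicit list of variables.

Next we provide indices and values. Let
$$\mathit{val}(x,w)\ :=\ \exists z\ \big((z^p-z)\cdot w=x\big).$$
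By Proposition 2.1, in a finite field of characteristic $p$ and for $w\ne0$, this formula says that $\mathrm{Tr}(x/w)=0$.

Call $t$ *good* for a set $A$ if $t+v\neq0$ for all $v\in A$ and the elements $1/(t+v)$, for $v\in A$, are linearly independent over $\mathbb F_p$. We regard $1/(t+v)$ as the *index* of $v$.

**Lemma 3.2** (Indices and Values). *Let $F$ be a finite field of characteristic $p$, and let $A\subseteq F$ have $N\geq1$ elements.*

1. *All but at most $Np^N$ elements $t\in F$ are good for $A$.*
2. *If $t$ is good for $A$, then for every $S\subseteq A$ there is $x\in F$ with $S=\{v\in A\mid F\models\mathit{val}(x,t+v)\}$.*

*Proof.* For a nonzero vector $(c_v)\in\mathbb F_p^A$, consider the polynomial
$$\sum_{v\in A}c_v\prod_{v'\in A\setminus\{v\}}(X+v').$$
It has degree less than $N$. It is nonzero, since it does not vanish at $X=-v$ when $c_v\ne0$. An element that is not good either lies in $-A$ or is a root of one of these polynomials. There are at most $N+(p^N-1)(N-1)\le Np^N$ such elements.

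For the second claim, independence gives a linear map $F\to\mathbb F_p$ that sends the indices of $S$ to $0$ and the other indices to $1$. By Proposition 2.1, this map is $y\mapsto\mathrm{Tr}(xy)$ for some $x$. ∎

**Example 3.3.** Let $F=\mathbb F_2(\omega)$ with $\omega^3=\omega+1$, and let $A=\{0,1\}$. The element $t=\omega$ is good, with indices $\omega^2+1$ and $\omega^2+\omega$. The elements $x=0,\,1,\,\omega^2,\,\omega$ assign to these indices the trace values $(0,0),\,(1,0),\,(0,1),\,(1,1)$, respectively.

## 4 Lower Bounds via Compressing Reductions

We first give the self-reduction. We then apply it repeatedly to a sentence that describes a computation.

### 4.1 An Exponential Decrease of the Parameter

**Auxiliary Variables.** We use a fresh existential variable $t$ to determine the indices. A universal variable $x$ ranges over assignments of values to indices, and a variable $v$ points to one index.

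**The Reduction.** Define
$$A^{+}(y)\ :=\ \forall x\,\Big[\ \forall v\,\big(A(v)\to\mathit{val}(x,t+v)\big)\ \to\ \exists z\,(z^p-z=x\cdot y)\ \Big]. \tag{1}$$
Formula (1) says that every assignment giving the value $0$ to all indices also gives the value $0$ to $y$. Let
$$\mathcal R(\psi):=\exists t\ \psi[A^+/A],$$
where every atom $A(\cdot)$ of $\psi$ is replaced by $A^+(\cdot)$ and bound variables are renamed as necessary.

**Lemma 4.1** (Exponential Gain). *Let $F$ be a finite field of characteristic $p$, and let $t$ be good for $A\subseteq F$. Then $A^+$ defines the $\mathbb F_p$-span of the indices of $A$. In particular, it defines a set of exactly $p^{|A|}$ elements.*

*Proof.* By Proposition 2.1, $A^+(y)$ holds if and only if every linear map $F\to\mathbb F_p$ that vanishes on all indices vanishes on $y$. This holds exactly when $y$ is in their span. The $|A|$ indices are linearly independent. ∎

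In Example 3.3, the only elements assigning $0$ to both indices are $0$ and $\omega^2+\omega+1$. Formula (1) defines the set $\{0,\ \omega+1,\ \omega^2+1,\ \omega^2+\omega\}$.

**Runtime and Correctness.** Iteration is cheap because $A$ occurs only once in Formula (1).

**Lemma 4.2** (Runtime and Quantifier Depth). *The sentence $\mathcal R^k(\psi)$ is computable in time polynomial in $k+\|\psi\|$. It has the form $\exists t_k\dots\exists t_1\ \psi[A^{(k)}/A]$, where $A^{(k)}$ is a $\Pi_{2k+1}$ formula.*

*Proof.* Each step preserves the number of occurrences of $A$ and adds a constant number of symbols and variables per occurrence. This gives the runtime.

Let $A^{(0)}=A$, which is in $\Pi_1$. Suppose that a $\Pi_j$ formula with $j\ge1$ is substituted for $A$ in (1). The premise inside the square brackets is then in $\Pi_{j+1}$. The implication is therefore in $\Sigma_{j+1}$, and the whole formula is in $\Pi_{j+2}$. The claim follows by induction. ∎

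**Theorem 4.3** (Correctness). *The map $\mathcal R$ is a compressing reduction.*

*Proof.* A model of $\mathcal R(\psi)$ becomes a model of $\psi$ when $A$ is reinterpreted as the set defined by $A^+$. This proves the first condition.

Now let $\psi$ be $2^N$-true, and let $N'\ge N$. Take a finite field $F$ of characteristic $p$ that has more than $N'p^{N'}$ elements and is large enough that $\psi$ holds for every set of size $p^{N'}\ge2^N$. For any $A\subseteq F$ of size $N'$, Lemma 3.2 provides a good $t$. By Lemma 4.1, $A^+$ then defines a set of size $p^{N'}$. Hence $\psi[A^+/A]$ holds. ∎

### 4.2 Tower-Hardness

We start from a routine encoding of computations.

**Lemma 4.4** ($\star$). *Let $M$ be a deterministic one-tape Turing machine that halts on all inputs. From an input $w$ of length $n\ge1$, one can compute in polynomial time a sentence $\theta=\exists\bar o\,\forall\bar\imath\,\exists h\ \mu$, where $\mu$ is quantifier-free and uses only binary relation symbols, such that:*

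1. *If $M$ rejects $w$, then $\theta$ has no model.*
2. *If $M$ accepts $w$ within $T$ steps, then $\theta$ has a model of every finite size $N\ge T+n+3$.*

We represent each relation symbol $R$ by one field variable $x_R$. Obtain $\mu^*$ from $\mu$ by replacing every atom $R(u,v)$ with $\mathit{val}(x_R,\ t+u+bv)$. Writing $A(\bar o)$ for the conjunction of $A$ over the entries of $\bar o$, let
$$\psi_w\ :=\ \exists b,t,(x_R)_R\ \exists\bar o\ \Big[A(\bar o)\wedge\forall\bar\imath\,\big(A(\bar\imath)\to\exists h\,(A(h)\wedge\mu^*)\big)\Big]. \tag{2}$$

**Lemma 4.5.** *If $M$ rejects $w$, then $\psi_w$ has no model. If $M$ accepts $w$ within $T$ steps, then $\psi_w$ is $(T+n+3)$-true.*

*Proof.* A model of $\psi_w$ yields a model of $\theta$ whose domain is the nonempty set $A$. This proves the first claim.

For the second, let $|A|=N\ge T+n+3$, and let the field be sufficiently large in terms of $N$. The map $(u,v)\mapsto u+bv$ is injective on $A^2$ for all but at most $N^4$ values of $b$. Fix such a $b$, and use Lemma 3.2 to choose $t$ good for the image of this map. Take a model of $\theta$ with domain $A$. By Lemma 3.2 again, each of its relations $R$ is represented by some $x_R$. ∎

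**Lower Bound Result.** We can now iterate the reduction.

**Theorem 4.6** (LB for Finite Fields). *Let $\mathcal T$ be a set of sentences that contains all logically valid sentences and contains no sentence that is false in all sufficiently large finite fields of characteristic $p$. Then $\mathcal T$ is TOWER-hard. For every $k\ge1$, its restriction to $\Pi_{2k+4}$ sentences is $k$-EXPTIME-hard.*

*Proof.* Let $M$ decide the complement of a language $L$ in time $T(n)$. Given $w$ of length $n$, choose $k,m\geq1$ with $\mathsf{tow}(k,m)\ge T(n)+n+3$. Obtain the ring sentence $\chi_w$ from $\mathcal R^k(\psi_w)$ by replacing $A(v)$ with $\bigvee_{i\le m}v=a_i$ and quantifying $a_1,\dots,a_m$ existentially at the front. By Lemma 4.2, this takes time polynomial in $n+k+m$.

If $w\in L$, then $M$ rejects $w$. By Lemma 4.5 and Theorem 4.3, $\chi_w$ has no model. Hence $\neg\chi_w\in\mathcal T$.

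If $w\notin L$, then $\psi_w$ is $\mathsf{tow}(k,m)$-true. Applying Theorem 4.3 $k$ times shows that $\mathcal R^k(\psi_w)$ is $m$-true. Choosing distinct $a_1,\dots,a_m$, we see that $\chi_w$ holds in all sufficiently large finite fields of characteristic $p$. Hence $\neg\chi_w\notin\mathcal T$.

For $L\in\mathrm{TOWER}$, we take $m=1$ and $k$ elementary in $n$, which gives an elementary reduction. For $L\in k$-EXPTIME, we keep $k$ fixed and take $m$ polynomial in $n$.

It remains to count blocks. In Formula (2), the predicate $A$ has been replaced by a $\Pi_{2k+1}$ formula, and $\mu^*$ is in $\Pi_2$. The subformula starting with $\exists h$ is therefore in $\Sigma_{2k+2}$, and the one starting with $\forall\bar\imath$ is in $\Pi_{2k+3}$. Thus $\chi_w\in\Sigma_{2k+4}$. ∎

**Corollary 4.7.** *The bounds of Theorem 4.6 hold for $\mathrm{FF}$, $\mathrm{FF}^\infty$, $\mathrm{FF}_p$, and $\mathrm{FF}^\infty_p$. They also hold for the theory of any class containing arbitrarily large finite fields of characteristic $p$, and for the complete theory of any pseudofinite field of characteristic $p$.*

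*Proof.* Each of these sets satisfies both hypotheses of the theorem. ∎

The reduction also gives an explicit bound on model sizes.

**Corollary 4.8** (LB for Smallest Models, $\star$). *For every $k$, there is a sentence of length polynomial in $k$ and quantifier depth $\mathcal O(k)$ that holds in some finite field, but in none with fewer than $\mathsf{tow}(k,1)$ elements.*

## 5 Algorithms Using Frobenius Descriptions

We now complement the lower bound. The algorithm translates a formula, block by block, into a condition on how the Frobenius automorphism acts on a finite set.

### 5.1 Descriptions

A tuple *lists* a set if the set of its entries equals that set. Repetitions are allowed.

**Definition 5.1** (Description). A *description* in the variables $x$ is a tuple $\mathcal D=(\alpha,\beta,e,B)$. Here $e,B\ge1$ are integers, and $\alpha(x,v)$ and $\beta(x,s,s')$ are quantifier-free formulas in which $s$ and $s'$ are $e$-tuples. We require that, in every algebraically closed field $K$ and for every $a$, the set $\alpha(a,K)$ contains $0$ and has at most $e$ elements. The size of $\mathcal D$ is $\|\alpha\|+\|\beta\|+e+B+|x|$.

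We say that $\mathcal D$ *describes* $\varphi(x)$ if, for all $q\ge B$, all tuples $a$ over $\mathbb F_q$, and all $s\in\Omega^e$ listing $\alpha(a,\Omega)$,
$$\mathbb F_q\models\varphi(a)\quad\Longleftrightarrow\quad\Omega\models\beta(a,s,\sigma s).$$

For example, "$x$ is a square" is described by $\alpha:=(v=0\vee v^2=x)$ and $\beta:=\bigwedge_i s_i=s_i'$, with $e=3$ and $B=1$.

A quantifier-free $\varphi$ is described by $(v=0,\varphi,1,1)$. To describe a negation, we negate $\beta$. It thus suffices to handle existential blocks.

### 5.2 Eliminating a Quantifier Block

Let $\mathcal D=(\alpha,\beta,e,B)$ describe $\varphi(x,y)$, where $y$ is a tuple. In this subsection, *elementary* refers to the size of $\mathcal D$.

Put $z=(y,s)$ and $m=|y|+e$. A permutation $\rho$ of $\{1,\dots,e\}$ acts on $z$ by permuting the entries of $s$. By Lemma 2.6, we can compute for each $\rho$ a quantifier-free formula $\xi_\rho(x,z)$ that expresses
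$$\text{“$s$ lists $\alpha(x,y,K)$, and $\beta(x,y,s,\rho s)$ holds.”}$$

**Lemma 5.2.** *Let $q\ge B$, and let $a$ be a tuple over $\mathbb F_q$. Then $\mathbb F_q\models\exists y\,\varphi(a,y)$ if and only if there are $\rho$ and $z\in\Omega^m$ with $\sigma z=\rho z$ and $\xi_\rho(a,z)$.*

*Proof.* Given such $\rho$ and $z=(b,s)$, we have $\sigma b=b$, so $b$ is a tuple over $\mathbb F_q$. Moreover, $\beta(a,b,s,\sigma s)$ holds, and hence so does $\varphi(a,b)$.

Conversely, suppose that $\varphi(a,b)$ holds. The set $\alpha(a,b,\Omega)$ is stable under $\sigma$. List its nonzero elements once each and fill the remaining positions with $0$. The resulting tuple $s$ satisfies $\sigma s=\rho s$ for some $\rho$, and then $\xi_\rho(a,b,s)$ holds. ∎

**Pieces.** We replace the search for $z$ by a search in a finite family. Let $\mathcal F$ consist of all polynomials $f(x,\pi z)$, where $f$ occurs in some $\xi_\rho$ and $\pi$ is a permutation. Let $d\ge1$ bound their degrees.

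For a tuple $a$ over an algebraically closed field $K$, the *pieces over $a$* form the smallest family of subsets of $K^m$ such that:

- $K^m$ and all components of the sets $V(f(a,\cdot))$, for $f\in\mathcal F$, are pieces;
- every component of the intersection of two pieces is a piece.

**Lemma 5.3.** *The degrees of all pieces over $a$ sum to at most $\delta:=(2+d|\mathcal F|)^{2^m}$.*

*Proof.* Let $\Delta_c$ be the sum of the degrees of the pieces of codimension at most $c$. When the second rule produces a new piece, that piece is properly contained in both of the intersected pieces. It therefore has larger codimension than either.

It follows that $\Delta_1\le1+d|\mathcal F|$ and, by Proposition 2.2, that $\Delta_c\le\Delta_{c-1}+\Delta_{c-1}^2$ for $c\geq2$. Hence $\Delta_c+1\le(\Delta_{c-1}+1)^2$, which gives the bound. ∎

A point $z$ of a piece $Z$ is *generic* if every $f(a,\cdot)$ with $f\in\mathcal F$ that vanishes at $z$ vanishes on all of $Z$. Generic points exist because $Z$ is irreducible, and they all satisfy the same atoms of $\xi_\rho(a,\cdot)$. Call $Z$ *$\rho$-accepting* if its generic points satisfy $\xi_\rho(a,\cdot)$.

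**Lemma 5.4** (From Points to Pieces). *Let $q\ge16(m+1)\delta^5$, and let $a$ be a tuple over $\mathbb F_q$. There is $z\in\Omega^m$ with $\sigma z=\rho z$ and $\xi_\rho(a,z)$ if and only if some $\rho$-accepting piece $Z$ over $a$ satisfies $\sigma Z=\rho Z$.*

*Proof.* Let $\tau=\rho^{-1}\sigma$. This is a homeomorphism of $\Omega^m$ in the Zariski topology, and it permutes the sets $V(f(a,\cdot))$. Hence it permutes the pieces.

($\Rightarrow$) Suppose that $\tau z=z$ and $\xi_\rho(a,z)$ holds. Let $Z$ be a piece of minimum dimension containing $z$. If $Z'$ is any piece containing $z$, then some component of $Z\cap Z'$ contains $z$. That component is a piece, so it equals $Z$. Thus $Z$ is the least piece containing $z$, and consequently $\tau Z=Z$.

If $f(a,z)=0$, then $z$ lies on a component of $V(f(a,\cdot))$, and this component contains $Z$. Hence $z$ is generic in $Z$, and $Z$ is $\rho$-accepting.

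($\Leftarrow$) Suppose that $\tau Z=Z$. It suffices to find a generic point of $Z$ fixed by $\tau$. Let $r=\dim Z$. The case $r=0$ is immediate, so assume $r\ge1$.

We first change coordinates. For each cycle of $\rho$ on the $m$ coordinates, of length $l$, choose a basis $\omega_1,\dots,\omega_l$ of $\mathbb F_{q^l}$ over $\mathbb F_q$. The Moore matrix $(\sigma^i\omega_j)_{0\le i<l,\,1\le j\le l}$ is invertible, and $\sigma$ permutes its rows cyclically. These blocks form an invertible matrix $G$ with $\sigma(G)=\rho G$. Hence $\tau(Gw)=G\,\sigma w$ for all $w$, and the fixed points of $\tau$ are exactly the points of $G\,\mathbb F_q^m$.

The non-generic points of $Z$ form a closed, $\tau$-stable set $Y$. It has dimension less than $r$ and degree at most $\delta\, d|\mathcal F|\le\delta^2$. The sets $G^{-1}Z$ and $G^{-1}Y$ are $\sigma$-stable, so Proposition 2.3 applies to both. The number of $\tau$-fixed points in $Z\setminus Y$ is therefore at least
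$$q^{r-1}\big(q-\delta^2\sqrt q-5\delta^{13/3}-\delta^2\big).$$
This is positive, since $\delta^2\sqrt q\le q/4$ and $5\delta^{13/3}+\delta^2\le6\delta^5<q/2$. ∎

**Codes.** Let $\nu$ be the number of monomials of degree at most $\delta^2$ in $m$ variables, and fix an order on them. We read the rows of a matrix $u\in K^{\nu\times\nu}$ as polynomials and write $V(u)$ for their common zero set.

The *code* of a piece $Z$ is the unique such matrix in reduced row echelon form whose rows span the polynomials of degree at most $\delta^2$ that vanish on $Z$. By Proposition 2.2, the code $u$ of $Z$ satisfies $V(u)=Z$.

**Lemma 5.5** ($\star$). *One can compute in elementary time quantifier-free formulas $\mathit{piece}(x,u)$ and $\mathit{acc}_\rho(x,u)$ with the following meaning in every algebraically closed field. The first says that $u$ is the code of a piece over $x$. For such $u$, the second says that $V(u)$ is $\rho$-accepting.*

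**Theorem 5.6** (Block Elimination). *From a description of $\varphi(x,y)$, one can compute a description of $\exists y\,\varphi(x,y)$ in elementary time.*

*Proof.* Let $e'=1+\delta\nu^2$ and $B'=\max\{B,\ 16(m+1)\delta^5\}$. Using Lemma 2.6, compute quantifier-free equivalents of
$$\alpha'(x,v):=\ v=0\ \vee\ \exists u\,\Big(\mathit{piece}(x,u)\wedge\bigvee_{i,j}v=u_{ij}\Big)$$
and
$$\begin{aligned}\beta'(x,s,s'):=\ \bigvee_\rho\exists u,u'\,\Big(&\mathit{piece}(x,u)\wedge\mathit{acc}_\rho(x,u)\wedge V(u')=\rho V(u)\\&\wedge\bigwedge_{i,j}\bigvee_{l\le e'}(u_{ij}=s_l\wedge u'_{ij}=s'_l)\Big).\end{aligned}$$
Both formulas have elementary size and constant quantifier depth. By Lemma 5.3, there are at most $\delta$ pieces, so $\alpha'$ defines a set of at most $e'$ elements.

Let $q\ge B'$, let $a$ be a tuple over $\mathbb F_q$, let $s$ list $\alpha'(a,\Omega)$, and let $s'=\sigma s$. For the code $u$ of a piece, the last conjunct of $\beta'$ says exactly that $u'=\sigma u$. In that case $V(u')=\sigma V(u)$.

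Thus $\beta'(a,s,\sigma s)$ says that, for some $\rho$, some $\rho$-accepting piece $Z$ satisfies $\sigma Z=\rho Z$. By Lemmas 5.2 and 5.4, this is equivalent to $\mathbb F_q\models\exists y\,\varphi(a,y)$. ∎

### 5.3 Deciding Sentences

Once all variables are eliminated, only boundedly many fields need to be examined.

**Lemma 5.7** (Small Fields, $\star$). *Let $\mathcal D=(\alpha,\beta,e,B)$ describe a sentence $\varphi$.*

1. *For each prime $p$, and for $p^k\ge B$, the truth of $\varphi$ in $\mathbb F_{p^k}$ depends only on $k$ modulo $e!$.*
2. *If $\varphi$ holds in some $\mathbb F_q$ with $q\ge B$, then it holds in some $\mathbb F_{q'}$ with $B\le q'\le Q$. Here $Q\geq B$ is a fixed elementary function of the size of $\mathcal D$.*

**Theorem 5.8** (UB for Finite Fields). *For each of $\mathrm{FF}$, $\mathrm{FF}^\infty$, $\mathrm{FF}_p$, and $\mathrm{FF}_p^\infty$, there is a constant $c$ such that membership of a sentence of length $n$ and quantifier depth $\ell\ge1$ can be decided in time $\mathsf{tow}(c\ell,n)$. Moreover, such a sentence that holds in some finite field holds in one with at most $\mathsf{tow}(\mathcal O(\ell),n)$ elements.*

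*Proof.* Given $\varphi$, apply Theorem 5.6 once per block to obtain a description of $\neg\varphi$. Each application adds a constant to the height of the tower. The description and the bound $Q$ therefore have size at most $\mathsf{tow}(\mathcal O(\ell),n)$.

By Lemma 5.7, a counterexample with $q\ge B$ yields both infinitely many counterexamples and one with $B\le q\le Q$. It thus suffices to evaluate $\varphi$ in the following fields:

- for $\mathrm{FF}$, all $\mathbb F_q$ with $q\le Q$;
- for $\mathrm{FF}^\infty$, all $\mathbb F_q$ with $B\le q\le Q$;
- for $\mathrm{FF}_p$, all $\mathbb F_{p^k}$ with $k<B+e!$;
- for $\mathrm{FF}^\infty_p$, all $\mathbb F_{p^k}$ with $B\le k<B+e!$.

Evaluation in $\mathbb F_q$ takes time $q^{\mathcal O(n)}$. The last claim follows by applying Lemma 5.7 to a description of $\varphi$ itself. ∎

Every sentence has a prenex form of quantifier depth at most its length. Together with Corollary 4.7, this gives our main result.

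**Theorem 5.9.** *The theories $\mathrm{FF}$ and $\mathrm{FF}^\infty$, and the theories $\mathrm{FF}_p$ and $\mathrm{FF}_p^\infty$ for every prime $p$, are TOWER-complete.*

**Corollary 5.10.** *No elementary-time algorithm converts every sentence into one of fixed quantifier depth that is equivalent over pseudofinite fields. In particular, Kiefe's normal form is not computable in elementary time.*

*Proof.* By Theorem 5.8, such an algorithm would decide $\mathrm{FF}^\infty$ in elementary time, contradicting Theorem 5.9. ∎

## 6 Conclusion

We have determined the complexity of the first-order theory of finite fields. It is TOWER-complete, already in any one fixed characteristic, and the tower height grows linearly with the number of quantifier blocks.

*Techniques:* Like the index-and-value self-reduction of [8], our reduction trades quantifiers for an exponentially smaller parameter. It requires a definable way of assigning values to indices, together with a finite definable set that represents all such assignments. In positive characteristic, the trace form provides both.

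*Future Work:* Our lower bound uses the polynomial $z^p-z$ for a fixed $p$. It therefore leaves open the complexity of the theory of the prime fields and of pseudofinite fields of characteristic zero. These theories might well be elementary. It is also open whether one quantifier block, rather than two, suffices for each additional exponential.

## Appendix

### A Omitted Proof for Section 2

*Proof of Lemma 2.6.* It suffices to eliminate one existential block. Convert the matrix to disjunctive normal form and treat each disjunct separately. Replace its inequations $g_j\ne0$ by the single equation $1-z_0\prod_jg_j=0$, where $z_0$ is a new existential variable.

We are left with a formula $\exists z\bigwedge_if_i(x,z)=0$. We may assume that $z$ has $m\ge2$ entries and that the degrees are bounded by some $d\ge3$. By Proposition 2.4, the formula fails exactly when $\sum_i g_if_i=1$ has a solution with $\deg g_i\le d^m$.

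This is a linear system in the coefficients of the $g_i$. It has elementary size, and its entries lie in $\mathbb Z[x]$. It is solvable if and only if its matrix and its augmented matrix have the same rank. The latter is a Boolean combination of conditions stating that minors vanish, and it does not depend on the characteristic. ∎

### B Omitted Proofs for Section 4

*Proof of Lemma 4.4.* We may assume that the tape is one-way infinite, that cell $0$ holds a marker $\#$ and is never visited, and that halting configurations repeat forever. Let $\Gamma$ be the finite set of cell contents, where a scanned cell also records the state. Let $\mathit{Tab}(i,j)\in\Gamma$ be the content of cell $j$ after $i$ steps. There is a function $\mathit{next}:\Gamma^3\to\Gamma$ with
$$\mathit{Tab}(i+1,j+1)=\mathit{next}\big(\mathit{Tab}(i,j),\mathit{Tab}(i,j+1),\mathit{Tab}(i,j+2)\big).$$

We use binary relation symbols $S$ and $C_a$ for $a\in\Gamma$. The prefix of $\theta$ is $\exists o_0\dots o_{n+1}\,\forall i,i',j,j',j''\,\exists h$. Its matrix $\mu$ is the conjunction of the following formulas:

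1. $S(i,h)$, and $S(o_l,o_{l+1})$ for $l\le n$.
2. $C_{\mathit{Tab}(0,l)}(o_0,o_l)$ for $l\le n+1$.
3. $C_{\mathrm{blank}}(o_0,j)\wedge S(j,j')\to C_{\mathrm{blank}}(o_0,j')$.
4. $C_\#(i,o_0)$.
5. For all $a,b,c\in\Gamma$,
$$S(i,i')\wedge S(j,j')\wedge S(j',j'')\wedge C_a(i,j)\wedge C_b(i,j')\wedge C_c(i,j'')\to C_{\mathit{next}(a,b,c)}(i',j').$$
6. $\neg C_a(i,j)$ for every $a$ that records the rejecting state.

In any model, (1) lets us extend $o_0,\dots,o_{n+1}$ to an infinite sequence with $S(o_l,o_{l+1})$ for all $l$. By (2)–(5) and induction on $i$, we have $C_{\mathit{Tab}(i,j)}(o_i,o_j)$ for all $i,j$. If $M$ rejects, this contradicts (6).

Suppose that $M$ accepts within $T$ steps, and let $N\ge T+n+3$. Take the domain $\{0,\dots,N-1\}$ with $o_l=l$. Let $S$ relate $i$ to $\min\{i+1,N-1\}$, and let $C_a(i,j)$ hold when $\mathit{Tab}(i,j)=a$. All rows of the table from $N-1$ onward are equal, and all columns from $N-1$ onward are blank. Capping an argument of $\mathit{Tab}$ at $N-1$ therefore does not change its value. This proves (5), and the other conjuncts are immediate. ∎

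*Proof of Corollary 4.8.* Let $A_0(v)$ be the formula $v=0$. Obtain $A_{i+1}$ by substituting $A_i$ for $A$ and $t_i$ for $t$ in Formula (1). Let $\mathit{good}_i$ be
$$\forall v\,\Big(A_i(v)\to t_i+v\ne0\ \wedge\ \exists x\,\big[\neg\mathit{val}(x,t_i+v)\wedge\forall v'\,(A_i(v')\wedge v'\ne v\to\mathit{val}(x,t_i+v'))\big]\Big).$$
In a finite field of characteristic $p$, this says that every index is defined and lies outside the span of the others. In other words, it says that $t_i$ is good for the set defined by $A_i$.

Consider the sentence $p\cdot1=0\ \wedge\ \exists t_0\dots t_{k-1}\bigwedge_{i<k}\mathit{good}_i$. It has the required length and depth. By Lemmas 3.2 and 4.1, it holds in all sufficiently large finite fields of characteristic $p$. In any finite field where it holds, Lemma 4.1 gives $|A_{i+1}|=p^{|A_i|}$ for $i<k$. Hence the field has at least $\mathsf{tow}(k,1)$ elements. ∎

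### C Omitted Proofs for Section 5

*Proof of Lemma 5.5.* We construct formulas of elementary size whose quantifier depth is bounded by an absolute constant, and then apply Lemma 2.6. Inclusions and equalities between unions and intersections of sets $V(u)$ can be expressed with one universal block.

*Components.* Let $W$ be closed of degree at most $\delta^2$. Call a set $V(u_1)$ a *candidate* if there is a matrix $u_2$ with
$$V(u_1)\cup V(u_2)=W\quad\text{and}\quad V(u_2)\ne W.$$
Every candidate contains a component of $W$, namely any component not contained in $V(u_2)$. Conversely, every component is a candidate. Indeed, both the component and the union of the remaining components have degree at most $\delta^2$, so Proposition 2.2 represents them by matrices.

The components of $W$ are therefore exactly the inclusion-minimal candidates. This condition has constant quantifier depth.

*Pieces.* Let $\mathit{piece}(x,u)$ say that there are matrices $u_1,\dots,u_\delta$ with the following properties:

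- Each $V(u_i)$ is $K^m$, a component of some $V(f(x,\cdot))$ with $f\in\mathcal F$, or a component of $V(u_j)\cap V(u_l)$ for some $j,l<i$.
- The matrix $u$ is in reduced row echelon form.
- A polynomial of degree at most $\delta^2$ lies in the row space of $u$ if and only if it vanishes on $V(u_\delta)$.

By induction on $i$, every $V(u_i)$ is a piece. In particular, each intersection in the first condition has degree at most $\delta^2$, so the characterization of components applies to it. Conversely, there are at most $\delta$ pieces, so each piece is the last member of such a sequence, padded at the front with copies of $K^m$.

*Acceptance.* Finally, let $\mathit{acc}_\rho(x,u)$ be
$$\exists z\in V(u)\ \Big[\xi_\rho(x,z)\wedge\bigwedge_{f\in\mathcal F}\big(f(x,z)=0\to\forall z'\in V(u)\ f(x,z')=0\big)\Big].\qquad∎$$

*Proof of Lemma 5.7.* For the first claim, the automorphism $a\mapsto a^p$ permutes the set $\alpha(\overline{\mathbb F}_p)$, which has at most $e$ elements. Its $e!$-th power fixes this set pointwise. Thus the tuple $\sigma s$ in Definition 5.1 depends only on $k$ modulo $e!$.

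For the second claim, we compare positive characteristic with characteristic zero.

*A number field.* Let $P\in\mathbb Z[v]$ be the product of $v$ and all nonzero polynomials occurring in $\alpha$. Let $c_0$ be its leading coefficient, $R\subseteq\overline{\mathbb Q}$ its set of roots, and $L=\mathbb Q(R)$.

In any algebraically closed field $K$ in which $c_0\ne0$, the infinitely many non-roots of $P$ all satisfy the same atoms of $\alpha$. Since $\alpha(K)$ is finite, it consists of roots of $P$. Fix a tuple $s\in R^e$ that lists $\alpha(\overline{\mathbb Q})$.

*Good primes.* Consider all nonzero values taken by the polynomials of $\alpha$ and $\beta$ at tuples over $R$. The numbers $c_0r$, for $r\in R$, are algebraic integers. Multiplying each value by $c_0^j$, where $j$ bounds the degrees of these polynomials, therefore makes it an algebraic integer.

Let $\Delta$ be the absolute value of the product of $c_0$ and the norms of these integers. The degree $[L:\mathbb Q]\le(\deg P)!$, the number of values, and the absolute values of their conjugates are all elementarily bounded. Hence so is $\Delta$.

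Let $p\nmid\Delta$, and let $\mathfrak p$ be a prime of $L$ above $p$. Reduction modulo $\mathfrak p$ maps $R$ onto the roots of $P$ in $\overline{\mathbb F}_p$. On tuples over $R$, it preserves the truth values of all atoms of $\alpha$ and $\beta$. In particular, the reduction of $s$ lists $\alpha(\overline{\mathbb F}_p)$.

Let $g\in\mathrm{Gal}(L/\mathbb Q)$ stabilize $\mathfrak p$ and induce $a\mapsto a^p$ on the residue field. Such an element always exists. For every $k$ with $p^k\ge B$, we obtain
$$\mathbb F_{p^k}\models\varphi\quad\Longleftrightarrow\quad L\models\beta(s,g^ks). \tag{3}$$

*Finding a small field.* Suppose that $\varphi$ holds in $\mathbb F_{p^k}$ with $p^k\ge B$.

If $p\mid\Delta$, choose $k'\equiv k\pmod{e!}$ with $B\le k'<B+e!$. By the first claim, $\varphi$ holds in $\mathbb F_{p^{k'}}$, and $B\le p^{k'}\le\Delta^{B+e!}$.

If $p\nmid\Delta$, then (3) gives $h\in\mathrm{Gal}(L/\mathbb Q)$ with $\beta(s,hs)$. Let $\zeta$ be a primitive root of unity of order $J=4\Delta\cdot B!$, put $L'=L(\zeta)$, and extend $h$ to $L'$.

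Proposition 2.5 provides a prime $p'\le2|\mathrm{disc}\,L'|^C$ that is unramified in $L'$ and has this extension as its Frobenius element at a suitable prime above $p'$. Every prime dividing $J$ ramifies in $\mathbb Q(\zeta)$. Hence $p'\nmid\Delta$ and $p'>B$. Applying (3) to $p'$ with exponent $1$ shows that $\mathbb F_{p'}\models\varphi$.

It remains to bound the discriminant. The degree $n'=[L':\mathbb Q]$ is at most $J\cdot(\deg P)!$. The field $L'$ has a $\mathbb Q$-basis consisting of monomials in the algebraic integers $\zeta$ and $c_0r$, for $r\in R$, with all exponents below $n'$. All conjugates of these monomials are elementarily bounded, and so is the discriminant of this basis. That discriminant is a nonzero integer multiple of $\mathrm{disc}\,L'$. Thus $p'$ is elementarily bounded. ∎
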